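\documentclass[12pt]{amsart}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,graphicx}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareRobustCommand{\Le}{\mbox{\reflectbox{\textup{L}}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pos}{(\Gr_{kn})_{>0}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[The positive Grassmannian is not the largest chamber]{The totally positive Grassmannian\\ is not the largest chamber}
\author{Claude}
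\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pl\"ucker coordinates cut the real Grassmannian $\Gr_{kn}$ into chambers, one of which is the totally positive part. A conjecture going back to Goodman and Pollack asserts that no chamber has larger volume. We disprove it in every sufficiently large rank $k$: for large $n$, a chamber built from the two real ovals of an elliptic normal curve is larger by a factor of at least $e^{k^2n/6}$. We also find the asymptotic volume of the totally positive part, using Talaska's totally positive base. For example, a random $\lfloor n/2\rfloor$-dimensional subspace of $\R^n$ is totally positive with probability $\exp(-(7\zeta(3)/16\pi^2+o(1))n^3)$.
\end{abstract}

\maketitle

The signs of the Pl\"ucker coordinates divide the real Grassmannian $\Gr_{kn}$ into chambers, one for each realizable uniform oriented matroid. In general these are as complicated as arbitrary semialgebraic sets \cite{Mnev}. The totally positive part $\pos$, which is the chamber of the alternating oriented matroid, is a striking exception. Postnikov \cite{Postnikov} parametrized it, and every cell in its closure, by $\Le$-coordinates. Talaska \cite{Talaska}, extending work of Speyer and Williams \cite{SW}, expressed these coordinates as monomials in a small set of Pl\"ucker coordinates.

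It is natural to ask how large this chamber is, and whether it is the largest. The volume of a chamber is the probability that $n$ Gaussian vectors in $\R^k$ have the corresponding order type. Following a question of Goodman and Pollack, Bokowski, Richter-Gebert, and Schindler \cite{BRS} estimated these probabilities in small cases. Their data supported the conjecture, which we call the Goodman--Pollack conjecture, that the alternating oriented matroid is the most probable one. For related work in rank three, see Valtr \cite{Valtr} and B\'ar\'any \cite{Barany} on random points in convex position, and Goaoc and Welzl \cite{GW} on random order types.

In this paper, we answer both questions. Theorem~\ref{thm:volume} shows that the normalized volume $p_{kn}$ of $\pos$ satisfies
\[
p_{kn}^{1/n}=e^{O(k\log n)}\prod_{j=1}^{k-1}\Bigl(2\sin\frac{\pi j}{n}\Bigr)^{k-j}
\]
uniformly in $k$ and $n$. Our main result, Theorem~\ref{thm:main}, shows that for all sufficiently large $k$ and all $n\geq n_0(k)$, some chamber has volume at least $e^{k^2n/6}p_{kn}$. Thus the conjecture fails by an exponential factor. It also fails when order types are counted up to relabeling and reorientation. We have not made the threshold for $k$ explicit, and our method does not decide small ranks such as $k=3$.

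The reason for the failure is geometric. The volume of $\pos$ is governed by the largest possible product of cyclically consecutive minors, which is attained by $n$ equally spaced points on a closed convex curve. An elliptic normal curve can have two real ovals, so $n$ points on it can be spaced twice as widely. Such a curve is not convex, but the group law keeps all minors of a suitable arithmetic progression away from zero. This use of the group law is borrowed from the orchard problem \cite{GT}. To turn wider spacing into larger volume, we perturb the points through a planar network made of the curls of Lam and Pylyavskyy \cite{LP}.

\section{Chambers and the totally positive base}\label{sec:defs}

In this section, we fix notation and recall what we need about $\Le$-coordinates.

Let $2\leq k<n$, and put $d=k(n-k)$ and $K=\binom k2$. Constants implied by $O(\cdot)$ are absolute, while those implied by $O_k(\cdot)$ may depend on $k$. We represent a point of $\Gr_{kn}$ as the row span of a $k\times n$ matrix $A$ with columns $v_1,\dots,v_n$. For a $k$-subset $J\subset[n]$, let $A_J$ be the submatrix in columns $J$ and let $P_J=\det A_J$. We write
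\[
\|P\|^2=\sum_JP_J^2=\det(AA^T).
\]

\begin{defn}
A \emph{chamber} is a nonempty subset of $\Gr_{kn}$ obtained by requiring all $P_J$ to be nonzero and prescribing their signs, up to a common sign. The chamber in which all signs agree is $\pos$. Let $\mu$ be the rotation-invariant probability measure on $\Gr_{kn}$, and set
\[
p_{kn}=\mu\bigl(\pos\bigr),\qquad \Pi_{kn}=\prod_{j=1}^{k-1}\Bigl(2\sin\frac{\pi j}{n}\Bigr)^{k-j}.
\]
\end{defn}

Note that $\Pi_{kn}\geq n^{-K}$. The row span of a standard Gaussian matrix has law $\mu$, and its chamber depends only on the directions of the columns. Hence, for every chamber $\cC$ and every $R>0$,
\begin{equation}\label{eq:ball}
\mu(\cC)=\frac{\vol\{A:\ |v_i|\leq R\text{ for all }i,\ \text{the row span of $A$ is in }\cC\}}{\vol(B_R)^n}.
\end{equation}
Here $\vol$ is Lebesgue measure and $B_R\subset\R^k$ is the ball of radius $R$, so that $\vol(B_R)=R^ke^{O(k\log k)}$.

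\begin{example}
For $k=2$, there are $2^{n-2}(n-1)!$ chambers, and signed permutations of the columns permute them transitively. So all chambers have the same volume, and $p_{2n}^{1/n}\sim e/(2n)$. For comparison, $\Pi_{2n}\sim2\pi/n$.
\end{example}

We read column indices modulo $n$. Let $P_{(i)}$ be the Pl\"ucker coordinate indexed by the cyclic interval $\{i-k+1,\dots,i\}$. The shift
\[
\sigma(v_1,\dots,v_n)=(v_2,\dots,v_n,(-1)^{k-1}v_1)
\]
permutes the Pl\"ucker coordinates and preserves $\pos$. If $a,b,c,e$ are cyclically ordered and lie outside a $(k-2)$-set $S$, then
\begin{equation}\label{eq:plucker}
P_{Sac}P_{Sbe}=P_{Sab}P_{Sce}+P_{Sae}P_{Sbc}.
\end{equation}

For $1\leq r\leq k$ and $1\leq c\leq n-k$, let
\[
M(r,c)=[1,r-1]\cup[r+c,k+c].
\]
These sets index Talaska's totally positive base for the top cell. Those with $r=1$ or $c=n-k$ are exactly the cyclic intervals other than $[k]$.

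\begin{thm}[{\cite{Postnikov}, \cite[Theorem 4.1 and Corollary 4.2]{Talaska}}]\label{thm:base}
Normalize $P_{[k]}=1$. The functions $z_{rc}=\log P_{M(r,c)}$ give a diffeomorphism $\pos\to\R^d$. Each $P_J$ is a Laurent polynomial in the $P_{M(r,c)}$ with nonnegative coefficients. In each of its monomials, the absolute values of the exponents sum to at most $n^5$.
\end{thm}

The last assertion is read off from Talaska's formulas. The weight of a path family is a product of at most $kd$ of the $\Le$-coordinates. Each of these is a monomial in the base with exponents at most $4$ in absolute value, and $4kd^2\leq n^5$.

\section{The volume of the totally positive Grassmannian}\label{sec:volume}

In this section, we show that $\mu$ is log-concave in the coordinates $z_{rc}$, locate its mode, and deduce the following estimate.

\begin{thm}\label{thm:volume}
For all $2\leq k<n$, we have $p_{kn}^{1/n}=\Pi_{kn}\,e^{O(k\log n)}$.
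\end{thm}

We record a consequence before turning to the proof.

\begin{cor}
If $n\to\infty$ and $k/n\to\alpha\in(0,1)$, then
\[
\frac{\log p_{kn}}{n^3}\longrightarrow-\frac1{2\pi^2}\sum_{m\geq1}\frac{\sin^2(\pi m\alpha)}{m^3}.
\]
For $\alpha=1/2$, the limit is $-7\zeta(3)/(16\pi^2)$.
\end{cor}

\begin{proof}
The quantity $n^{-2}\log\Pi_{kn}$ is a Riemann sum for $\int_0^\alpha(\alpha-x)\log(2\sin\pi x)\,dx$. Integrate the series $\log(2\sin\pi x)=-\sum_{m\geq1}m^{-1}\cos(2\pi mx)$ term by term.
\end{proof}

The proof of Theorem~\ref{thm:volume} uses three lemmas about the function
\[
F=\frac{P_{(1)}P_{(2)}\cdots P_{(n)}}{\|P\|^n}
\]
on $\pos$. The first is a version of the familiar formula for the canonical form of the top cell \cite{ABCGPT}.

\begin{lemma}\label{lem:density}
On $\pos$ we have $d\mu=c_{kn}F\,dz$, for a constant $c_{kn}=e^{O(nk\log n)}$.
\end{lemma}

\begin{proof}
In the chart $A=(\mathrm{Id}\mid X)$, the measure $\mu$ is the matrix Cauchy distribution \cite[Chapter 4]{GN}:
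\[
d\mu=c_{kn}\|P\|^{-n}dX,\qquad c_{kn}=\pi^{-d/2}\prod_{j=0}^{k-1}\frac{\Gamma((n-j)/2)}{\Gamma((k-j)/2)}.
\]
The minor $P_{M(r,c)}$ involves only entries $X_{r'c'}$ with $r'\geq r$ and $c'\leq c$. Its derivative with respect to $X_{rc}$ is $\pm P_{M(r+1,c-1)}$, where we set $M(k+1,c)=M(r,0)=[k]$. The change of variables is therefore triangular, and
\[
dX=\prod_{r,c}\frac{P_{M(r,c)}}{P_{M(r+1,c-1)}}\,dz=P_{(1)}\cdots P_{(n)}\,dz.\qedhere
\]
\end{proof}

The maximum of $F$ occurs at the cyclically symmetric point studied by Karp \cite{Karp}.

\begin{lemma}\label{lem:max}
The maximum of $F$ on $\pos$ is $F_0=(\Pi_{kn}n^{-k/2})^n$.
\end{lemma}

\begin{proof}
Consider the matrix with entries $e^{2\pi\ii mj/n}$, where $j\in[n]$ indexes the columns and $m=-\frac{k-1}2,-\frac{k-3}2,\dots,\frac{k-1}2$ indexes the rows. Its row span is the complexification of a real subspace $x_0$. Up to a common factor of modulus one, its maximal minors are the positive numbers
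\[
\prod_{j<j'\text{ in }J}2\sin\frac{\pi(j'-j)}n .
\]
Its rows are orthogonal and have length $\sqrt n$. Thus $x_0\in\pos$ and $F(x_0)=F_0$.

As an operator on $\R^n$, the shift $\sigma$ has $n$ distinct complex eigenvalues, and it preserves $x_0$. Its eigenvalues on the tangent space $\operatorname{Hom}(x_0,\R^n/x_0)$ are ratios of distinct eigenvalues, so none of them is $1$. Since $F$ is $\sigma$-invariant, $x_0$ is a critical point of $F$.

By Theorem~\ref{thm:base}, $\|P\|^2$ is a positive combination of exponentials of linear functions of $z$. Hence $\log\|P\|$ is convex in $z$, while each $\log P_{(i)}$ is linear. So $\log F$ is concave, and its critical point is a global maximum.
\end{proof}

\begin{lemma}\label{lem:growth}
On $\pos$ we have $|z_{rc}|\leq-\log F$ for all $r$ and $c$.
\end{lemma}

\begin{proof}
Rescale so that $\|P\|=1$. All Pl\"ucker coordinates are then at most $1$, and each $P_{(i)}$ is at least $F$. It suffices to show that $P_{M(r,c)}\geq F$ when $c<n-k$. For $a\in\Z/n$ and $0\leq j\leq k$, put
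\[
J(a,j)=[a,a+j-1]\cup[a+j+c,a+k+c-1],\qquad Q_j=\prod_{a\in\Z/n}P_{J(a,j)}.
\]
For $0<j<k$, relation \eqref{eq:plucker} for the four elements $a$, $a+j$, $a+j+c$, $a+k+c$ gives
\[
P_{J(a,j)}P_{J(a+1,j)}\geq P_{J(a,j+1)}P_{J(a+1,j-1)}.
\]
Thus $Q_j^2\geq Q_{j-1}Q_{j+1}$. Since $Q_0=Q_k=F$, we get $Q_j\geq F$ for all $j$. Every factor of $Q_j$ is therefore at least $F$, and $M(r,c)=J(1,r-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
By Lemma~\ref{lem:density}, it is enough to prove that $\int F\,dz=F_0e^{O(nk\log n)}$. On the cube of side $n^{-6}$ centered at $z(x_0)$, Theorem~\ref{thm:base} shows that each $P_J$ is within a factor $e^{1/n}$ of its value at $x_0$. So $F\geq e^{-2}F_0$ on this cube, which gives the lower bound.

For the upper bound, take $\beta=n^{-3}$. By Lemmas~\ref{lem:max} and~\ref{lem:growth},
\[
\int F\,dz\leq F_0^{1-\beta}\int_{\R^d}e^{-\beta\|z\|_\infty}dz=F_0^{1-\beta}\,d!\,(2/\beta)^d.
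\]
Finally, $F_0^{-\beta}\leq n$ and $d\leq nk$.
\end{proof}

\section{A sharper upper bound in fixed rank}\label{sec:upper}

When $k$ is fixed, the error term in Theorem~\ref{thm:volume} is too large for a comparison between chambers. In this section, we remove its dependence on $n$.

\begin{thm}\label{thm:upper}
For each $k\geq2$ and all sufficiently large $n$, we have $p_{kn}^{1/n}\leq\Pi_{kn}\,e^{O(k\log k)}$.
\end{thm}

We will replace the $z_{rc}$ by the turning angles of the polygon $v_1,\dots,v_n$. Suppose that all $P_J$ are positive. For $i\in\Z/n$ and $0\leq m<k$, let $E_{i,m}$ be the span of $v_{i-m+1},\dots,v_i$, with $E_{i,0}=0$. Define $h_{i,m}$, and for $m\geq1$ the angle $\varphi_{i,m}\in(0,\pi/2]$, by
\[
h_{i,m}=\dist(v_i,E_{i-1,m}),\qquad\sin\varphi_{i,m}=h_{i,m}/h_{i,m-1}.
\]
Then $\sin\varphi_{i,m}$ is the \emph{gap} between $E_{i,m}$ and $E_{i-1,m}$, that is, the largest distance from a unit vector of one to the other.

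\begin{defn}
Let $\cY$ be the set of $k\times n$ matrices $A$ such that all $P_J>0$, all $|v_i|\leq2\sqrt k$, and some $k$-subset $I$ satisfies $\|A_I\|\leq2$ and $\|A_I^{-1}\|\leq2$ in operator norm.
\end{defn}

\begin{lemma}\label{lem:turning}
There is a number $\Phi=e^{O(k)}$, independent of $n$, such that $\sum_{i,m}\varphi_{i,m}\leq\Phi$ for all $A\in\cY$.
\end{lemma}

\begin{proof}
Multiplying by $A_I^{-1}$ preserves positivity and changes gaps by a factor of at most $4$. So we may assume that $A_I$ is the identity, and bound the sum of the gaps for each fixed $m$. Discard the indices $i$ for which $\{i-m,\dots,i\}$ meets $I$ or wraps around from $n$ to $1$. There are at most $2k^2$ of them. The remaining indices form at most $k+1$ runs of consecutive integers, and we consider one run.

For an $m$-subset $S\subset[k]$, let $\xi_i(S)$ be the minor of $A$ in rows $S$ and columns $[i-m+1,i]$. Then $\xi_i(S)=\pm P_{[i-m+1,i]\cup B}$, where $B\subset I$ indexes the standard basis vectors outside $S$. The sign is constant along the run. The space $E_{i,m}$ is the graph over $\R^S$ of a $(k-m)\times m$ matrix $Y_i^S$, whose entries are $\pm\xi_i(S')/\xi_i(S)$ for the sets $S'$ differing from $S$ in one element.

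Each entry has constant sign and monotone absolute value along the run. To see this, let $B$ and $B'$ differ by exchanging $b$ for $b'$, named so that $i-m,i,b,b'$ are cyclically ordered. This order is the same throughout the run. With $T=[i-m+1,i-1]\cup(B\cap B')$, relation \eqref{eq:plucker} gives
\[
\frac{P_{T\cup\{i,b'\}}}{P_{T\cup\{i,b\}}}>\frac{P_{T\cup\{i-m,b'\}}}{P_{T\cup\{i-m,b\}}},
\]
as claimed.

Let $\overline Y_i^S$ be obtained by replacing each entry $y$ by $\min(|y|,2)$. Given $i$, choose $S$ to maximize $|\xi_i(S)|$, so that the entries of $Y_i^S$ lie in $[-1,1]$. We claim that
\[
\sin\varphi_{i,m}\leq\|\overline Y_i^S-\overline Y_{i-1}^S\|_1,
\]
where the norm is the sum of the absolute values of the entries. If some entry of $Y_{i-1}^S$ exceeds $2$ in absolute value, the right side is at least $1$. Otherwise it equals $\|Y_i^S-Y_{i-1}^S\|_1$, which bounds the gap between the two graphs. Summing over the run and over all $S$, and using monotonicity, we obtain at most $2m(k-m)\binom km$.
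\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first reduce to $\cY$. Let $\cX$ be the set of matrices with all $P_J>0$ and all $|v_i|\leq1$. For $A\in\cX$, choose $I$ to maximize $P_I$, and write $A=A_IX$. By Cramer's rule, $X$ lies in the set $\cX_I\subset\R^d$ of matrices with $X_I=\mathrm{Id}$, positive maximal minors, and entries in $[-1,1]$. The map $(g,X)\mapsto gX$ has Jacobian $|\det g|^{n-k}$, and $\det A_I\leq1$. Hence
\[
\vol\cX\leq\vol(B_1)^k\sum_I\vol\cX_I.
\]
On the other hand, if $\|g-\mathrm{Id}\|\leq1/2$ and $X\in\cX_I$, then $gX\in\cY$ and $\det g\geq2^{-k}$. So $\vol\cX_I\leq O_k(1)\,2^{kn}\vol\cY$. By \eqref{eq:ball},
\begin{equation}\label{eq:toY}
p_{kn}\leq O_k(n^k)\,e^{O(nk\log k)}\vol\cY.
\end{equation}

For $A\in\cY$, put $r_i=|v_i|$ and
\[
q_i=\prod_{m=0}^{k-1}h_{i,m}=r_i^k\prod_{m=1}^{k-1}\sin^{k-m}\varphi_{i,m}.
\]
Gram--Schmidt gives $P_{(i)}=\prod_{m=0}^{k-1}h_{i-k+1+m,m}$, so $\prod_iq_i=\prod_iP_{(i)}$. Also
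\[
\det(AA^T)\leq\bigl(\operatorname{tr}(AA^T)/k\bigr)^k\leq(4n)^k.
\]
Lemma~\ref{lem:max} now shows that $\prod_iq_i\leq(2^k\Pi_{kn})^n$. Let $n'=n-k+1$, and let $\cY'\subset\cY$ be the subset on which
\[
Q:=q_kq_{k+1}\cdots q_n\leq(2^k\Pi_{kn})^{n'}.
\]
The shift $\sigma$ preserves $\cY$ and volume, and it rotates the $q_i$. By averaging, every element of $\cY$ has a shift in $\cY'$. Thus $\vol\cY\leq n\vol\cY'$.

Given $v_{i-1},\dots,v_{i-k+1}$, orthonormalize them in this order and complete the result to an orthonormal basis. In each of the $2^k$ orthants of that basis, $r_i$ and the $\varphi_{i,m}$ are spherical coordinates for $v_i$, and
\[
dv_i=q_i\,\frac{dr_i}{r_i}\prod_{m=1}^{k-1}\frac{d\varphi_{i,m}}{\sin\varphi_{i,m}}.
\]
We use these coordinates for $i=k,\dots,n$. Set $\beta=k^{-2}$ and $\beta_m=\beta(k-m)$. On $\cY'$, Lemma~\ref{lem:turning} gives
\[
Q\leq(2^k\Pi_{kn})^{(1-\beta)n'}\,Q^\beta\,\exp\Bigl(n-\frac n\Phi\sum_{i=k}^n\sum_m\varphi_{i,m}\Bigr).
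\]
The integral of the right side factors over $i$ and $m$. Since $\sin^{\beta_m-1}\varphi\leq\frac\pi2\varphi^{\beta_m-1}$ on $(0,\pi/2]$, we obtain
\[
\vol\cY'\leq O_k(1)\,e^n\Biggl[2^k(2^k\Pi_{kn})^{1-\beta}\,\frac{(2\sqrt k)^{\beta k}}{\beta k}\prod_{m=1}^{k-1}\frac\pi2\,\Gamma(\beta_m)\Bigl(\frac\Phi n\Bigr)^{\beta_m}\Biggr]^{n'}.
\]
Here $\Gamma(\beta_m)\leq1/\beta_m\leq k^2$ and $\sum_m\beta_m=\beta K\leq1/2$. Moreover $\Pi_{kn}^{-\beta}n^{-\beta K}\leq1$. So the bracket is at most $\Pi_{kn}e^{O(k\log k)}$. Substitute this into \eqref{eq:toY} and take $n$th roots. The discrepancy $\Pi_{kn}^{n'-n}$ is polynomially bounded in $n$, so it is absorbed in the error term when $n$ is large.
\end{proof}

\section{Perturbing a sequence through a planar network}\label{sec:network}

In this section, we construct a family of perturbations of a sequence of vectors. The family has large volume, yet it barely changes Vandermonde determinants.

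Put $a=1-1/k$ and $\varepsilon=k^{-6}$. On sequences $y=(y_i)_{i\in\Z}$ of at most polynomial growth, define mutually inverse operators
\[
(Ly)_i=ky_i-(k-1)y_{i-1},\qquad(Cy)_i=\frac1k\sum_{r\geq0}a^ry_{i-r}.
\]
The operator $C$ is a multiple of a curl \cite{LP}. For increasing tuples $I=(i_1,\dots,i_t)$ and $J=(j_1,\dots,j_t)$, its minor $C_{IJ}$ equals $k^{-t}a^{\Sigma I-\Sigma J}$ if $j_1\leq i_1<j_2\leq i_2<\dots<j_t\leq i_t$, and is zero otherwise. Here $\Sigma$ denotes the sum of the entries.

\begin{defn}
A \emph{weighting} is an array of positive numbers $w_{s,i}$, for $0\leq s<k$ and $i\in\Z$, with $|\log w_{s,i}|\leq\varepsilon$. Let $W_s$ be the diagonal operator with entries $w_{s,i}$. We associate to the weighting the operators
\[
H=W_0\,C\,W_1\,C\cdots C\,W_{k-1},\qquad G=HL^{k-1}.
\]
\end{defn}

If all weights are $1$, then $G$ is the identity. In general,
\begin{equation}\label{eq:decay}
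(Gy)_i=\sum_{r\geq0}g_{i,r}\,y_{i-r},\qquad g_{i,r}=O_k\bigl((1+r)^ka^r\bigr).
\end{equation}
For a tuple $x$, let $V(x)=\prod_{s<s'}(x_{s'}-x_s)$. For $I=(i_1<\dots<i_t)$ and $r\in\Z_{\geq0}^t$, put $|r|=\Sigma r$ and
\[
\gamma_I(r)=g_{i_1,r_1}\cdots g_{i_t,r_t}\,\frac{V(I-r)}{V(I)}.
\]
For $t\leq k$ we have $|V(I-r)/V(I)|\leq(1+|r|)^K$. So $\gamma_I(r)$ decays exponentially in $|r|$, uniformly in $I$ and in the weighting.

\begin{lemma}\label{lem:vandermonde}
For every weighting and every $I$ of size $t\leq k$, the sums
\[
U=\sum_r\gamma_I(r),\qquad U'=\sum_r|r|\,\gamma_I(r)
\]
satisfy $|U-1|\leq2k^{-4}$ and $|U'|\leq4/k$.
\end{lemma}

\begin{proof}
The case $t=0$ is trivial. Let our operators act on functions on $\Z^t$ by acting in every variable. Then $U\,V(I)$ is the value at $I$ of $GV$, and $U'\,V(I)$ is the value at $I$ of $G$ applied to $V(x)(\Sigma I-\Sigma x)$.

The function $V(x)$ is the determinant of the powers $x_s^m$ with $0\leq m<t$. The function $V(x)\Sigma x$ is the same determinant with the exponent $t-1$ replaced by $t$. Since $Lx^m=x^m+(k-1)mx^{m-1}+\cdots$, row operations give
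\[
L^{k-1}V=V,\qquad L^{k-1}(V\,\Sigma x)=V\,(\Sigma x+\lambda),\qquad\text{where }\lambda=t(k-1)^2.
\]
These functions are antisymmetric. Summing over increasing tuples $J$, we therefore have
\[
U=\sum_JH_{IJ}\frac{V(J)}{V(I)},\qquad U'=\sum_JH_{IJ}\frac{V(J)}{V(I)}\,(\Sigma I-\Sigma J-\lambda).
\]

Let $H^0=C^{k-1}$, and put $\pi(J)=H^0_{IJ}V(J)/V(I)\geq0$. When all weights are $1$, we have $U=1$ and $U'=0$. So $\pi$ is a probability distribution, and under it the nonnegative quantity $\Sigma I-\Sigma J$ has mean $\lambda$.

Expand $H_{IJ}$ by the Cauchy--Binet formula. Each term is a nonnegative term of $H^0_{IJ}$ multiplied by $kt\leq k^2$ weights. Hence $H_{IJ}=\kappa(J)H^0_{IJ}$, where $|\kappa(J)-1|\leq e^{\varepsilon k^2}-1\leq2k^{-4}$. This proves the bound on $U$. For $U'$, we get
\[
|U'|=\Bigl|\sum_J\pi(J)\,(\kappa(J)-1)\,(\Sigma I-\Sigma J-\lambda)\Bigr|\leq2k^{-4}\cdot2\lambda\leq4/k.\qedhere
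\]
\end{proof}

\begin{lemma}\label{lem:jacobian}
Let $v=(v_i)_{i\in\Z}$ be a bounded sequence in $\R^k$. Suppose that for every weighting, the sequence $\tilde v=Gv$ satisfies
\[
|\det(\tilde v_{i-k+1},\dots,\tilde v_i)|\geq\delta_i>0\qquad\text{for }1\leq i\leq m.
\]
Then the set of all resulting matrices $(\tilde v_1,\dots,\tilde v_m)$ has volume at least $\prod_{i=1}^me^{-k}\varepsilon^k\delta_i$.
\end{lemma}

\begin{proof}
For $1\leq i\leq m$, let the products $e_{s,i}=w_{0,i}w_{1,i}\cdots w_{s,i}$ range independently over $[1,1+\varepsilon]$. Set all other weights equal to $1$. Every such choice is a weighting.

Define sequences $y^0=W_0^{-1}\tilde v$ and $y^{s+1}=W_{s+1}^{-1}Ly^s$. Then $y^{k-1}=L^{k-1}v$ does not depend on the weights, and
\[
y_i^s=a\,y_{i-1}^s+k^{-1}w_{s+1,i}\,y_i^{s+1}\qquad(0\leq s\leq k-2).
\]
Unrolling this recursion gives $\tilde v_i=\sum_{s=0}^{k-1}e_{s,i}\,b_{s,i}$, where
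\[
b_{s,i}=a\,k^{-s}y^s_{i-1}\quad(s\leq k-2),\qquad b_{k-1,i}=k^{1-k}y_i^{k-1}.
\]
The vectors $b_{s,i}$ depend only on the weights at positions less than $i$.

For $s\leq k-2$, the vector $b_{s,i}$ is a linear combination of $\tilde v_{i-1},\dots,\tilde v_{i-1-s}$. The coefficient of the last of these is $\pm a^{s+1}$ divided by a product of $s+1$ weights. Also $b_{k-1,i}$ equals $\tilde v_i/e_{k-1,i}$ modulo the other $b_{s,i}$. Therefore
\[
|\det(b_{0,i},\dots,b_{k-1,i})|\geq a^Ke^{-\varepsilon(K+1)}\delta_i\geq e^{-k}\delta_i.
\]
It follows that the map $(e_{s,i})\mapsto(\tilde v_1,\dots,\tilde v_m)$ is injective and block triangular, with Jacobian at least $\prod_ie^{-k}\delta_i$ in absolute value. Its domain has volume $\varepsilon^{km}$.
\end{proof}

\section{A larger chamber}\label{sec:elliptic}

In this section, we apply the perturbations of Section~\ref{sec:network} to points on an elliptic curve, and prove our main result.

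\begin{thm}\label{thm:main}
There is a constant $k_0$ such that for every $k\geq k_0$ and all sufficiently large $n$, some chamber $\cC$ of $\Gr_{kn}$ satisfies
\[
\mu(\cC)\geq e^{k^2n/6}\,\mu\bigl(\pos\bigr).
\]
\end{thm}

Order types are often counted up to relabeling and reorientation, so we first check that this does not rescue the conjecture. Call two chambers \emph{equivalent} if a signed permutation of the columns takes one to the other.

\begin{cor}
For $k\geq k_0$ and all sufficiently large $n$, the chambers equivalent to $\cC$ have larger total volume than those equivalent to $\pos$.
\end{cor}

\begin{proof}
Signed permutations preserve $\mu$, so it suffices to show that the stabilizer of a chamber has order at most $4n^{k-1}$. There are at most $n^{k-2}$ choices for the images of $1,\dots,k-2$. Modulo the span of $v_1,\dots,v_{k-2}$, the other columns give distinct lines in a plane. The chamber determines their cyclic order up to reversal, which leaves at most $2n$ choices for the permutation. The signs are then determined up to a common sign.
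\end{proof}

We now describe the curve. Let $\theta_1,\dots,\theta_4$ be the Jacobi theta functions with modulus $\tau=\ii/2$, normalized so that $\theta_1$ has its zeros on $\Z+\tau\Z$. On $\R$ they are real and periodic, and their real zeros are simple and lie in $\frac12\Z$. The function $\theta_4$ is positive on $\R$. We have $\theta_1'(0)=2\pi\eta^3$, where
\begin{equation}\label{eq:eta}
\eta=e^{-\pi/24}\prod_{m\geq1}(1-e^{-\pi m})=0.8377\ldots,\qquad\tfrac12\log(2\eta^2)=0.1695\ldots>\tfrac16.
\end{equation}

\begin{defn}
For $\nu\in\{0,1\}$, the \emph{oval} $v^\nu(x)=(v^\nu_j(x))_{j\in\Z/k}$ is given by
\[
v^\nu_j(x)=\sum_{m\in j+\nu k/2+k\Z}\exp\Bigl(-\frac{\pi m^2}{2k}+2\pi\ii mx\Bigr).
\]
\end{defn}

For real $x$, both ovals lie in the real subspace $\{y\in\mathbb{C}^k:\overline{y_j}=y_{-j}\}$. We identify this subspace isometrically with $\R^k$, which changes determinants only by a constant of modulus one. Comparing the sum with an integral gives $|v^\nu(x)|\leq1+\sqrt{2k}$.

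\begin{lemma}\label{lem:theta}
For real $x_1,\dots,x_{k-b}$ and $y_1,\dots,y_b$, the determinant of the vectors $v^0(x_s)$ and $v^1(y_t)$ equals
\[
c_b\,\Theta_b(\Sigma x+\Sigma y)\prod_{s<s'}\theta_1(x_{s'}-x_s)\prod_{t<t'}\theta_1(y_{t'}-y_t)\prod_{s,t}\theta_4(x_s-y_t).
\]
Here $\Theta_b$ is one of $\theta_1,\dots,\theta_4$, the constant $c_b$ is nonzero, and $|c_0|=|c_k|=\eta^{-(k-1)(k-2)/2}$.
\end{lemma}

\begin{proof}
Macdonald's identity of type $A_{k-1}$ \cite{Macdonald}, in determinant form \cite{RS}, states that for complex $z_1,\dots,z_k$,
\[
\det\bigl(v^0_j(z_s)\bigr)=c\,\eta^{-(k-1)(k-2)/2}\,\Theta(\Sigma z)\prod_{s<s'}\theta_1(z_{s'}-z_s).
\]
Here $|c|=1$, and $\Theta$ is $\theta_1$ for even $k$ and $\theta_3$ for odd $k$. Completing the square in the defining series gives
\begin{gather*}
v^1(y)=e^{-\pi k/8}e^{\pi\ii ky}\,v^0(y+\tau/2),\qquad
\theta_1(u+\tau/2)=\ii\,e^{\pi/8}e^{-\pi\ii u}\,\theta_4(u),\\
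\Theta(u+b\tau/2)=c'e^{\pi b^2/8}e^{-\pi\ii bu}\,\Theta_b(u),
\end{gather*}
where $|c'|=1$ and $\Theta_b$ is a Jacobi theta function. Substitute $z=(x,y+\tau/2)$. The nonconstant exponential factors cancel, because
\[
k\,\Sigma y-b(\Sigma x+\Sigma y)-\bigl((k-b)\Sigma y-b\,\Sigma x\bigr)=0.
\]
For $b=k$, the remaining factors $e^{-\pi k^2/8}$ and $e^{\pi k^2/8}$ cancel as well.
\end{proof}

We put $m_0=\lceil n/2\rceil$ points on the first oval and $m_1=\lfloor n/2\rfloor$ points on the second. Let
\[
N=\Bigl\lceil\Bigl(1+\frac1k\Bigr)(m_0+k)\Bigr\rceil,\qquad x_i=\frac1N\Bigl(i+\frac1{4k}\Bigr),\qquad v_i^\nu=v^\nu(x_i)\quad(i\in\Z).
\]
From here on, subscripts on $v^\nu$ refer to these points. The spacing $1/N$ has two useful properties. If $-k<i,i'\leq m_0$, then $|x_i-x_{i'}|\leq k/(k+1)$. And any sum $u$ of $k$ of the numbers $x_i$ has the form $(\ell+\frac14)/N$ with $\ell\in\Z$, so that
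\begin{equation}\label{eq:avoid}
\dist\bigl(u,\tfrac12\Z\bigr)\geq\frac1{4N}.
\end{equation}

Choose a weighting for each oval, and let $\tilde v^0$ and $\tilde v^1$ be the perturbed sequences. For subsets $I_0,I_1$ of the integer interval $(-k,m_0]$ with $|I_0|+|I_1|=k$, let $D$ be the determinant of the vectors $v_i^\nu$ with $i\in I_\nu$. Let $\widetilde D$ be the corresponding determinant of the vectors $\tilde v_i^\nu$. By Lemma~\ref{lem:theta} and \eqref{eq:avoid}, $D\neq0$.

\begin{lemma}\label{lem:stable}
Uniformly in the weightings and in $I_0,I_1$, we have
\[
\widetilde D/D=1+O(1/k)+O_k(1/N).
\]
\end{lemma}

\begin{proof}
For $r=(r^0,r^1)\in\Z_{\geq0}^k$, let $D(r)$ be the unperturbed determinant at the indices $I_0-r^0$ and $I_1-r^1$. By \eqref{eq:decay} and multilinearity, $\widetilde D$ is the sum over $r$ of $D(r)$ times the corresponding product of coefficients $g_{i,r}$. We compare $D(r)$ with $D$ one factor at a time, using Lemma~\ref{lem:theta}.

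Write $\theta_1(u)=u\,\vartheta(u)$. The linear factors contribute
\[
\frac{V(I_0-r^0)}{V(I_0)}\cdot\frac{V(I_1-r^1)}{V(I_1)}.
\]
The functions $\vartheta$ and $\theta_4$ are Lipschitz on $\R$, and are bounded away from zero for $|u|\leq k/(k+1)$. So the $K$ factors involving them together contribute $1+O_k((1+|r|)^K/N)$.

It remains to treat $\Theta=\Theta_{|I_1|}$. Let $u$ be its argument in $D$, so that its argument in $D(r)$ is $u-|r|/N$. By \eqref{eq:avoid}, we have $1/\Theta(u)=O(N)$. Taylor's formula gives
\[
\frac{\Theta(u-|r|/N)}{\Theta(u)}=1-\rho|r|+O(|r|^2/N),\qquad\text{where }\rho=\frac{\Theta'(u)}{N\Theta(u)}=O(1).
\]

Since the $\gamma_I(r)$ decay exponentially, the error terms sum to $O_k(1/N)$. Let $U_\nu$ and $U'_\nu$ be the sums of Lemma~\ref{lem:vandermonde} for $I_\nu$. Then
\begin{align*}
\widetilde D/D&=\sum_r\gamma_{I_0}(r^0)\,\gamma_{I_1}(r^1)\,(1-\rho|r|)+O_k(1/N)\\
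&=U_0U_1-\rho\,(U_0'U_1+U_0U_1')+O_k(1/N),
\end{align*}
and Lemma~\ref{lem:vandermonde} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k$ large, and then $n$ large in terms of $k$. Lemma~\ref{lem:stable} gives $1/2\leq\widetilde D/D\leq2$ for all choices. Hence all of the matrices
\begin{equation}\label{eq:family}
(\tilde v^0_1,\dots,\tilde v^0_{m_0},\ \tilde v^1_1,\dots,\tilde v^1_{m_1})
\end{equation}
represent points of a single chamber $\cC$. The ovals are Lipschitz, so \eqref{eq:decay} gives
\[
\tilde v_i^\nu=\Bigl(\sum_rg_{i,r}\Bigr)v_i^\nu+O_k(1/N).
\]
By Lemma~\ref{lem:vandermonde} with $t=1$, all columns of \eqref{eq:family} have length at most $R=2(1+\sqrt{2k})$.

Next we estimate consecutive minors on one oval. Put $u_i=x_{i-k+1}+\dots+x_i$, and let $\Theta$ be $\Theta_0$ or $\Theta_k$ as appropriate. By Lemma~\ref{lem:theta}, as $n\to\infty$,
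\begin{align*}
|\det(v^\nu_{i-k+1},\dots,v^\nu_i)|
&=\eta^{-(k-1)(k-2)/2}\,|\Theta(u_i)|\prod_{j=1}^{k-1}\theta_1(j/N)^{k-j}\\
&=(1+o(1))\,|\Theta(u_i)|\,\eta^{k^2-1}\prod_{j=1}^{k-1}\Bigl(\frac{2\pi j}N\Bigr)^{k-j}\\
&=|\Theta(u_i)|\,(2\eta^2)^{k^2/2}\,\Pi_{kn}\,e^{O(k)}.
\end{align*}
In the last step we used $n/N\to2k/(k+1)$ and $\Pi_{kn}\sim\prod_j(2\pi j/n)^{k-j}$.

The numbers $u_1,\dots,u_{m_\nu}$ are spaced $k/N$ apart in an interval of length at most $k$. For $0<\delta\leq1$, at most $O(\delta N+k)$ of them lie within $\delta$ of $\frac12\Z$. Together with \eqref{eq:avoid}, this gives
\[
\sum_{i=1}^{m_\nu}\log\frac1{\dist(u_i,\frac12\Z)}\leq\int_{1/(4N)}^1O(\delta N+k)\,\frac{d\delta}\delta=O(N+k\log N).
\]
Since $|\Theta(u)|$ is at least a constant times $\dist(u,\frac12\Z)$, we get $\prod_i|\Theta(u_i)|\geq e^{-O(n)}$ for large $n$.

Now apply Lemma~\ref{lem:jacobian} to each oval, taking $\delta_i$ to be half the absolute value of the unperturbed consecutive minor. The weightings of the two ovals are independent. So the matrices \eqref{eq:family} fill a set of volume at least
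\[
\Bigl((2\eta^2)^{k^2/2}\,\Pi_{kn}\,e^{-O(k\log k)}\Bigr)^n.
\]
By \eqref{eq:ball} and Theorem~\ref{thm:upper},
\[
\Bigl(\frac{\mu(\cC)}{p_{kn}}\Bigr)^{1/n}\geq(2\eta^2)^{k^2/2}\,e^{-O(k\log k)}.
\]
By \eqref{eq:eta}, the right side exceeds $e^{k^2/6}$ once $k$ is large enough.
\end{proof}

We do not know which chamber is the largest, or whether every chamber has volume at most $n^{-Kn}e^{O_k(n)}$. The latter question has consequences already for $k=3$. If $n$ points in the unit square span only triangles of area at least $\alpha$, then each point can be moved by a constant multiple of $\alpha$ without changing the order type. Their chamber thus has volume at least $\alpha^{2n}e^{-O(n)}$. A positive answer would therefore give the bound $O(n^{-3/2})$ in Heilbronn's triangle problem.

\end{document}
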